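\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noline,noend,boxed]{algorithm2e}
\usepackage[colorlinks=true]{hyperref}
\DontPrintSemicolon

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\textsf{LazyPath}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}

\title{Subcubic Exact Linear Optimization over 0/1 Polytopes\\ and Other Well-Scaled Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider linear programs in standard form with $n$ variables whose feasible region is well scaled but whose costs are arbitrary real numbers. Exact algorithms whose operation count is independent of the costs go back to Tardos. The fastest published approach restarts an approximate solver up to $n$ times, which takes about $n^{\omega+1}\ge n^3$ arithmetic operations. We show that the restarts are unnecessary. Our path-following method finds exact primal and dual solutions in a near-linear number of steps, each of which changes at most one weight of a least-squares problem. Each step reduces to polylogarithmically many entry updates and entry queries of a dynamic matrix inverse.
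\begin{itemize}
\item Suppose that no variable vanishes on the whole feasible region, and let $\Lambda$ be the largest ratio between two nonzero entries of a homogenized vertex or extreme ray. We solve the program exactly in $\Ot(n^{2.37}\log(n+\Lambda))$ expected operations, with no other assumption on the constraint matrix. This covers 0/1 polytopes, for which $\Lambda=1$, and Markov decision processes with discount $\gamma$, for which $\Lambda\le n/(1-\gamma)$.
\item It follows that $Ax=b$, $x\ge0$ can be solved exactly for every real $b$ within the same bound, with the circuit imbalance of $A$ in place of $\Lambda$. So can every linear program with an integer matrix of small subdeterminants in which one of the right-hand side and the cost vector is a small integer vector.
\end{itemize}
\end{abstract}

\section{Introduction}

We consider the problem of solving a linear program exactly, in a number of arithmetic operations that does not depend on its cost vector. The input is a matrix $A\in\R^{m\times n}$ with $m\le n$, together with vectors $b\in\R^m$ and $c\in\R^n$. The program and its dual are
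\begin{align*}
(P)\quad \min\ & c^\top x & (D)\quad \max\ & b^\top y\\
\text{s.t. }& Ax=b,\ x\ge0 & \text{s.t. }& A^\top y+s=c,\ s\ge0 .
\end{align*}
In many applications the feasible region $P=\{x\ge0:Ax=b\}$ is numerically tame while $c$ is not. In combinatorial optimization the vertices of $P$ are often 0/1 vectors, and the costs are arbitrary. In a Markov decision process with discount $\gamma$, the nonzero entries of a vertex lie between $1$ and $n/(1-\gamma)$, whatever the rewards are. Deciding whether $Ax=b$, $x\ge0$ has a solution is also a problem of this kind. By Farkas' lemma it asks for the minimum of the arbitrary function $b^\top y$ over a cone that depends only on $A$.

The standard approach to such problems is \emph{variable fixing}, due to Tardos \cite{Tar86}. One solves the program to inverse-polynomial accuracy, concludes that some variable is zero in every optimal solution, deletes that variable, and starts again. The costs may involve $n$ very different scales, and one approximate solve sees only the largest scale that remains. Thus $n$ rounds may be needed. A second approach is to take layered least-squares steps inside an interior point method \cite{VY96,DHNV20}.

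Approximate solvers now run in about $n^\omega$ time, where $\omega$ is the matrix multiplication exponent \cite{CLS19,vdB20,LP26}. Dadush, Natura, and V\'egh \cite{DNV20} showed how to use these solvers for variable fixing. Their algorithm solves the feasibility problem with $O(m)$ approximate solves. When $m=\Theta(n)$ this costs about $n^{\omega+1}$ operations, which is cubic even if $\omega=2$. The published bounds that we know for 0/1 polytopes and for Markov decision processes are also at least cubic (see Appendix~\ref{app:previous}). This leaves the following question.

\emph{Open question: Can these problems be solved exactly in a truly subcubic number of operations, independently of the costs?}

\subsection{Our Contributions}

(1) We answer the question affirmatively. We show that:
\begin{itemize}
\item Exact optimization over a polyhedron of vertex ratio $\Lambda$ (Definition~\ref{def:ratio}) that contains a positive point reduces to $\Ot(n\log(n+\Lambda))$ simple steps. A step changes one scalar parameter and at most one weight in a least-squares problem.
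\item A step can be carried out in $\Ot(n^{\zeta})$ amortized operations, where $\zeta$ is the exponent for entry updates and entry queries of a dynamic matrix inverse. One can take $\zeta=1.407$ by \cite{BNS19}, and $\zeta=1.37$ by also using the recent bound $\omega\le9/4$ \cite{OAI26}.
\end{itemize}
(2) We deduce the same running time for linear feasibility in Tardos's framework, and for linear programs in which one of $b$ and $c$ is unrestricted. For feasibility with $m=\Theta(n)$, the exponent drops from $\omega+1$, currently $3.25$, to $2.37$.

\subsection{Technical Overview}

\textbf{Well-scaled polyhedra.} Our main result is the following. Throughout, $\zeta$ is any admissible exponent in the sense of Definition~\ref{def:zeta}, such as $1.37$.

\begin{theorem}\label{thm:main}
Suppose that $P$ contains a point with all coordinates positive, that $P$ has vertex ratio $\Lambda$, and that $(P)$ has a finite optimum. There is a Las Vegas algorithm that, given $A$, $b$ and $c$, finds strictly complementary optimal solutions of $(P)$ and $(D)$ in $\Ot(n^{1+\zeta}\log(n+\Lambda))$ expected operations.
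\end{theorem}

\begin{corollary}\label{cor:apps}
Any real linear function can be minimized in $\Ot(n^{1+\zeta})$ expected operations over a polytope $\{x\ge0:Ax=b\}$ that has 0/1 vertices and on which no variable is identically zero. An optimal policy of a Markov decision process with $n$ state-action pairs and discount $\gamma<1$ can be found in $\Ot(n^{1+\zeta}\log\frac{2n}{1-\gamma})$ expected operations.
\end{corollary}

The algorithm follows a central path, and it \emph{freezes} a variable at its current value once that value falls below a threshold $\eta=(n\Lambda)^{-O(1)}$. We measure progress by the value of the barrier function. The path parameter may cover an unbounded range, but freezing keeps the barrier below $O(n\log(1/\eta))$. Each step that moves along the path raises the barrier by a fixed inverse-polylogarithmic amount, however large a jump in the parameter this requires.

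To make the steps cheap, we replace the barrier by its quadratic expansion around a reference point, and we \emph{refresh} one coordinate of the reference point at a time. The main estimate, Lemma~\ref{lem:drift}, says that over any $k$ consecutive steps the squared relative changes of the unrefreshed coordinates sum to a small multiple of $k$. The triangle inequality would only give $k^2$. The estimate has two uses. It shows that refreshing in at most half of the steps keeps the expansion accurate. It also shows that the coordinates to refresh can be found from a sketch with $\Ot(k)$ rows, so that the whole iterate never has to be computed in a single step.

It remains to obtain exact solutions. The frozen values are not zero, and we have no control over the conditioning of $A$. We handle this by decomposing the iterate into vertices, of which those that use a frozen variable have negligible total weight. The dual solution takes another idea, since its slacks may span many scales. We show that the history of the path parameter determines the scale of each slack up to a polynomial factor. After rescaling, finding a dual optimum is a single well-conditioned feasibility problem.

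\textbf{Bounded circuit imbalance.} Let $\kappa(M)$ be the circuit imbalance of the kernel of a matrix $M$ (see Section~\ref{sec:notation}). Applying Theorem~\ref{thm:main} to auxiliary polytopes gives two results that need no positive point.

\begin{theorem}\label{thm:feas}
There is a Las Vegas algorithm that, given $A$ and $b$, finds either $x\ge0$ with $Ax=b$, or $y$ with $A^\top y\ge0$ and $b^\top y<0$, in $\Ot(n^{1+\zeta}\log(n+\kappa(A)))$ expected operations.
\end{theorem}

\begin{theorem}\label{thm:lp}
Let $\kappa_b=\kappa([A\ \ {-b}])$ and $\kappa_c=\kappa\big(\big[\begin{smallmatrix}A&0\\ c^\top&1\end{smallmatrix}\big]\big)$. There is a Las Vegas algorithm that finds optimal solutions of $(P)$ and $(D)$, or correctly reports that one of them is infeasible, in $\Ot(n^{1+\zeta}\log(n+\min\{\kappa_b,\kappa_c\}))$ expected operations.
\end{theorem}

For example, let $A$ be an integer matrix whose subdeterminants are at most $\Delta\ge1$ in absolute value. If $b$ is integral then $\kappa_b\le\Delta(1+\norm{b}_1)$, and $c$ may be arbitrary. If $c$ is integral then $\kappa_c\le\Delta(1+\norm{c}_1)$, and $b$ may be arbitrary.

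Several ingredients come from earlier work. Lazy weight updates originate with Karmarkar \cite{Kar84}. Detecting stale coordinates by sketching their changes over dyadic intervals is standard in robust interior point methods \cite{BLSS20,DLY21}. Storing all maintained quantities in the inverse of one matrix follows van den Brand \cite{vdB21}. Simplifying the instance within a single interior point run appears in the incremental flow algorithms of Chen et al.\ \cite{CKLMP24}. Bounding the work by the behavior of individual coordinates of the central path is related to straight line complexity \cite{ADLNV22}.

\paragraph{Future Work.}
(a) We do not reach the time $n^{\omega+o(1)}$ of approximate solvers. Any improvement to dynamic matrix inverses carries over to our bounds, but the data structure of \cite{BNS19} gives only $n^{2.25}$ if $\omega=2$. (b) We do not treat programs in which both $b$ and $c$ are unrestricted. There a variable can pass through many scales without being zero at the optimum, so it cannot be frozen. (c) Our bounds count real arithmetic operations. We do not analyze bit complexity.

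\textbf{Paper Structure.} Section~\ref{sec:notation} fixes the model and lists the results that we cite. Section~\ref{sec:alg} presents the path-following algorithm and bounds its number of steps. Section~\ref{sec:exact} obtains exact solutions from three runs of it. Section~\ref{sec:speed} implements the steps and proves Theorem~\ref{thm:main}, and Section~\ref{sec:apps} derives the applications. The proofs for Sections~\ref{sec:alg} and~\ref{sec:exact} are in the Appendix.

\section{Notation and Problem Statement}\label{sec:notation}

We work in the real model of computation, with arithmetic, comparisons, square roots and random bits at unit cost. The notation $\Ot(f)$ hides factors polylogarithmic in $n$ and in the logarithm of the relevant parameter ($\Lambda$, $\kappa$ or $1/\eta$). We write $\one$ for the all-ones vector, $e_i$ for the $i$th unit vector, and $x_S$ for the restriction of $x$ to a set $S$. Kernels, orthogonal projections and solutions of linear systems can be computed in $n^{\omega+o(1)}$ operations \cite{IMH82}. We therefore assume that every constraint matrix has full row rank.

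\begin{defn}[Vertex ratio]\label{def:ratio}
Let $K=\{(p,\tau)\in\R^{n+1}_{\ge0}:Ap=\tau b\}$. The \textbf{vertex ratio} of $P$ is the largest ratio between two nonzero entries of an extreme ray of $K$.
\end{defn}

The extreme rays of $K$ are spanned by the vectors $(p,1)$ for vertices $p$ of $P$, and by the vectors $(p,0)$ for extreme rays $p$ of the recession cone of $P$. Let $\OPT$ be the optimal value of $(P)$. Optimal solutions $x$ and $(y,s)$ are \emph{strictly complementary} if $x+s>0$.

\begin{center}
\framebox{\textbf{Goal:} Find $x$ and $(y,s)$, feasible for $(P)$ and $(D)$, with $x^\top s=0$ and $x+s>0$.}
\end{center}

A nonzero vector of a subspace $W$ is \emph{elementary} if its support is minimal. The \emph{circuit imbalance} $\kappa(W)$ is the largest ratio between the absolute values of two nonzero entries of an elementary vector, with $\kappa(\{0\})=1$. For a matrix $M$ we put $\kappa(M)=\kappa(\ker M)$.

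\begin{fact}[see \cite{ENV22}]\label{fact:kappa}
We have $\kappa(W)=\kappa(W^\perp)$. For every nonzero $w\in W$ there is an elementary $g\in W$ with $g_iw_i>0$ whenever $g_i\ne0$. For a nonzero integer matrix $M$, $\kappa(M)$ is at most the largest absolute value of a subdeterminant of $M$.
\end{fact}

We use two algorithmic tools. Let $\omega(\alpha,\beta,\gamma)$ be the exponent for multiplying an $N^\alpha\times N^\beta$ matrix by an $N^\beta\times N^\gamma$ matrix.

\begin{fact}[Dynamic matrix inverse \cite{BNS19}]\label{fact:inverse}
Let $0\le\alpha\le\beta\le1$. There is a deterministic data structure that preprocesses a nonsingular $N\times N$ matrix $M$ in $N^{\omega+o(1)}$ operations. It then supports changing an entry of $M$, provided that $M$ stays nonsingular, and reading an entry of $M^{-1}$. Each takes at most
\[
\big(N^{\alpha+\beta}+N^{\omega(1,\alpha,\beta)-\alpha}+N^{\omega(1,1,\beta)-\beta}\big)N^{o(1)}
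\]
operations.
\end{fact}

\begin{defn}[Admissible exponent]\label{def:zeta}
A number $\zeta>\omega-1$ is \textbf{admissible} if some deterministic data structure supports the two operations of Fact~\ref{fact:inverse} in $O(N^\zeta)$ amortized time after $O(N^{1+\zeta})$ preprocessing.
\end{defn}

The value $1.407$ is admissible by \cite{BNS19}. Lemma~\ref{lem:zeta} in the Appendix shows that $1.37$ is admissible.

\begin{fact}[CountSketch \cite{CCF04}]\label{fact:sketch}
For $k\ge1$ and $0<\delta<1/2$ there is a random matrix $\Phi$ with $n$ columns, $O(k\log(n/\delta))$ rows and $O(n\log(n/\delta))$ nonzero entries that has the following property. For each fixed $u\in\R^n$, one can compute from $\Phi u$, in $O(n\log(n/\delta))$ operations, a vector $\hat u$ such that $\norm{\hat u-u}_\infty\le\norm{u}_2/\sqrt k$ with probability at least $1-\delta$.
\end{fact}

\section{A Path-Following Algorithm with One-Coordinate Updates}\label{sec:alg}

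This section describes the algorithm \ALG. Its input is $(A,b,c)$ with $A\one=b$, and a threshold $0<\eta<1/2$. For now we only count its steps. The cost of a step is the subject of Section~\ref{sec:speed}.

\paragraph{Parameters.} Let $L$ be the least positive integer for which the numbers
\[
\epsilon=\frac1{2000L^4},\qquad h=5L\epsilon,\qquad \sigma=2h^3=\frac{\epsilon^2}{8L},\qquad
T=\Big\lceil\frac{4n\,(14+\lceil\log_2(2/\eta)\rceil)}{\sigma}\Big\rceil+6L+1
\]
satisfy $T<2^L$. Then $L=O(\log(2n\log_2(1/\eta)))$ and $T=\Ot(n\log(1/\eta))$. Note that $h\le1/400$ and $h^2\le\epsilon$.

\paragraph{State.} The algorithm stores a reference point $\bar x\in\R^n_{>0}$, a set $F$ of frozen coordinates, and a parameter $\lambda\ge0$. We use the barrier $\sum_i\phi(x_i)$, where $\phi(x)=x-1-\ln x$. Its quadratic expansion around $\bar x$ is
\[
Q(x)=\sum_i q(x_i;\bar x_i),\qquad q(x_i;\bar x_i)=x_i-1-\ln\bar x_i-v_i+\frac{v_i^2}2,\qquad v_i=\frac{x_i}{\bar x_i}-1 .
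\]
Let $\cA=\{x:Ax=b,\ x_F=\bar x_F\}$. The \emph{iterate} $x=x(\lambda)$ is the minimizer of $Q(x)+\lambda c^\top x$ over $\cA$. It has the form $x(\lambda)=x(0)-\lambda g$, and
\begin{equation}\label{eq:E}
E:=c^\top g=\sum_i(g_i/\bar x_i)^2,\qquad Q(x(\lambda))=Q(x(0))+\lambda^2E/2 .
\end{equation}
We have $E=0$ exactly when $c^\top x$ is constant on $\cA$. Put $z_i=(1-v_i)/\bar x_i$, so that $\nabla Q(x)=\one-z$. The iterate satisfies
\begin{equation}\label{eq:opt}
z^\top d=\one^\top d+\lambda c^\top d\qquad\text{for all $d\in\ker A$ with $d_F=0$.}
\end{equation}

\paragraph{Steps.} There are two kinds of steps.
\begin{itemize}
\item To \emph{advance}, replace $\lambda$ by $\sqrt{\lambda^2+2\sigma/E}$.
\item To \emph{refresh} a coordinate $i\notin F$, let $x$ be the current iterate and set $\bar x_i\gets x_i$. If $x_i\le\eta$, add $i$ to $F$ and keep $\lambda$. Otherwise, let $\lambda$ be the least nonnegative number for which the new iterate costs at most $c^\top x$. Refreshing a coordinate that is already frozen does nothing.
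\end{itemize}
Algorithm~\ref{alg:lazy} schedules these steps. A superscript $t$ denotes a value at time $t$, that is, just after step $t$. We write $V^t=Q^t(x^t)$. Initially $x^0=\one$, $v^0=0$ and $V^0=0$.

\begin{algorithm}[ht]
$\bar x\gets\one$; $F\gets\emptyset$; $\lambda\gets0$; $S_0,\dots,S_{L-1}\gets\emptyset$\;
\For{$t\gets1$ \KwTo $T$}{
 \lIf{$E=0$}{stop}
 $k\gets t\bmod 2L$\;
 \lIf{$k<L$ and $S_k\ne\emptyset$}{remove the smallest $i$ from $S_k$ and refresh $i$}
 \lElse{advance}
 \For{each $j<L$ such that $2^j$ divides $t$}{
  $S_j\gets\{i:\ i\text{ was not refreshed in the last $2^j$ steps, and }|v_i^t-v_i^{t-2^j}|\ge\epsilon\}$\;
 }
}
\caption{Algorithm \ALG$(A,b,c,\eta)$.}\label{alg:lazy}
\end{algorithm}

\begin{theorem}\label{thm:path}
At every time $t$ in a run of \ALG, equation \eqref{eq:opt} holds, and:
\begin{enumerate}
\item[(a)] for all $i$ we have $|v_i|\le h$, $\frac12\le x_iz_i\le1$ and $x_i\ge\eta/2$, and for $i\in F$ we have $x_i\le\eta$;
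\item[(b)] if $\one^\top x\le14n$, then $t<T$.
\end{enumerate}
\end{theorem}

\subsection{Analysis of \ALG}

Call a time $t$ \emph{valid} if $\norm{v^t}_\infty\le h$. The task is to show that every time is valid. We begin with the effect of a single step.

\begin{lemma}\label{lem:step}
Suppose that time $t-1$ is valid. Then $c^\top x^t\le c^\top x^{t-1}$. If step $t$ is an advance then $V^t-V^{t-1}=\sigma$, and if it is a refresh then $|V^t-V^{t-1}|\le\sigma/2$. A coordinate refreshed in step $t$ has $|v_i^t|\le\epsilon$, and every other coordinate has $|v_i^t-v_i^{t-1}|\le\epsilon$.
\end{lemma}

The cost never rises and $F$ only grows. Hence each iterate minimizes its quadratic over a convex set that contains all later iterates. This gives a Pythagorean inequality, with a small error for each refresh.

\begin{lemma}\label{lem:drift}
Suppose that all times up to $t$ are valid, and let $r<t$. Let $U$ be the set of coordinates that are not refreshed in steps $r+1,\dots,t$. Then
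\[
\sum_{i\in U}(v_i^t-v_i^r)^2\le4\sigma(t-r)\qquad\text{and}\qquad\norm{v^t-v^r}_2^2\le t-r .
\]
\end{lemma}

In particular, a new list $S_j$ has at most $4\sigma2^j/\epsilon^2=2^j/(2L)$ elements. One step in every $2L$ is reserved for $S_j$, so the list is emptied within the next $2^j$ steps. A coordinate is therefore refreshed before it can move far.

\begin{lemma}\label{lem:valid}
Every time in a run of \ALG\ is valid.
\end{lemma}

Theorem~\ref{thm:path} follows, because about half of the steps or more are advances and the barrier is bounded. The details are in Appendix~\ref{app:alg}.

\section{Exact Primal and Dual Solutions}\label{sec:exact}

We now solve $(P)$ and $(D)$ with three runs of \ALG. In this section we assume the hypotheses of Theorem~\ref{thm:main}, and that an upper bound $\Lambda$ on the vertex ratio is known. The first and third runs both use the following lemma.

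\begin{lemma}[Centering]\label{lem:center}
Let $\mathcal B\subseteq\R^n$ be an affine space that contains a point of $[1/R,R]^n$, where $R\ge1$ is given. One run of \ALG\ on $n+1$ variables with $\eta=1/(12n^2R^2)$ yields a point $x^\circ\in\mathcal B$ such that
\[
\frac1{12nR}\le x_i^\circ\le5nR\quad\text{for all }i,\qquad\text{and}\qquad\sum_i\frac{p_i}{x_i^\circ}\le12n\quad\text{for all }p\in\mathcal B\cap[0,R]^n .
\]
\end{lemma}

For each of the $n+1$ coordinates, choose an extreme ray of $K$ that is positive in that coordinate and has largest entry $1$. Such rays exist because $P$ contains a positive point. Their sum has all entries in $[1/\Lambda,n+1]$. Dividing by its last entry shows that Lemma~\ref{lem:center} applies to $\{x:Ax=b\}$ with $R=(n+1)\Lambda$. Every vertex of $P$ lies in $[0,R]^n$. After replacing each variable $x_i$ by $x_i/x_i^\circ$, we may thus assume that
\begin{equation}\label{eq:normal}
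\one\in P,\qquad \one^\top p\le12n\ \text{ for every vertex $p$},\qquad P\text{ has vertex ratio at most }\Gamma:=60n^2R^2\Lambda .
\end{equation}

The second run is \ALG$(A,b,c,\eta)$ on this rescaled instance, where
\[
\xi=\frac1{64n\Gamma},\qquad\eta=\frac{\xi}{240n^3\Gamma}.
\]
The remaining lemmas concern this run. The first shows that freezing at a small positive value is almost the same as freezing at zero.

\begin{lemma}\label{lem:near}
At every time, $\one^\top x\le14n$, and there is a point $\hat x\in P$ with $\hat x_F=0$, $\hat x\le2x$ and $\norm{\hat x-x}_2\le\xi/8$.
\end{lemma}

By Theorem~\ref{thm:path}(b), the run therefore ends with $E=0$. We \emph{mark} coordinate $i$ at the first time $t_i$ at which $\bar x_i\le\xi$, if there is such a time. Let $N$ be the set of all marked coordinates. For $(p,\tau)\in K$ define
\[
\gap(p,\tau)=c^\top p-\tau\cdot\OPT\ge0 .
\]

\begin{lemma}\label{lem:gap}
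Let $(p,\tau)$ be an extreme ray of $K$ with largest entry $1$, and suppose that $\supp(p)$ meets $N$. Let $t$ be the first time at which a coordinate of $\supp(p)$ is marked. Then $\lambda^t\gap(p,\tau)\ge1$.
\end{lemma}

This lemma shows that marked coordinates vanish in all optimal solutions, which gives the primal optimum. Its quantitative form gives the scales of the dual slacks.

\begin{lemma}\label{lem:primal}
Let $\tilde x$ be the orthogonal projection of the final iterate onto $\{x:Ax=b,\ x_N=0\}$. Then $\tilde x$ is optimal for $(P)$, and $\tilde x_i>0$ for all $i\notin N$.
\end{lemma}

\begin{lemma}\label{lem:dual}
For $i\in N$ let $\mu_i=\max_{r\le t_i}\lambda^r$, and let $R'=240n/(\eta\xi)$. Then every $\mu_i$ is positive, and the affine space
\[
\mathcal D=\big\{(\mu_is_i)_{i\in N}:\ s\in c+\im A^\top,\ s_i=0\text{ for all }i\notin N\big\}
\]
contains a point with all coordinates in $[1/R',R']$.
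\end{lemma}

Algorithm~\ref{alg:exact} puts these pieces together. Its vector $s$ is positive on $N$ and zero elsewhere. Hence $(y,s)$ is feasible for $(D)$ and strictly complementary to $\tilde x$. In all three runs, $\log(1/\eta)=O(\log(n+\Lambda))$.

\begin{algorithm}[ht]
Apply Lemma~\ref{lem:center} to $\{x:Ax=b\}$, and rescale the variables so that \eqref{eq:normal} holds\;
Run \ALG$(A,b,c,\eta)$, recording $N$ and the numbers $\mu_i$\;
Compute $\tilde x$ as in Lemma~\ref{lem:primal}\;
If $N\neq\emptyset$, apply Lemma~\ref{lem:center} to $\mathcal D$ and $R'$ to get a positive point $u\in\mathcal D$\;
Set $s_i=u_i/\mu_i$ for $i\in N$ and $s_i=0$ otherwise, and solve $A^\top y=c-s$\;
Undo the rescaling and \Return{$\tilde x$, $(y,s)$}
\caption{Exact solution of $(P)$ and $(D)$.}\label{alg:exact}
\end{algorithm}

\section{Speeding Up \ALG}\label{sec:speed}

A step of \ALG\ needs only a few numbers: one coordinate of the iterate, $c^\top x(0)$, and $E$. We read them from the inverse of a matrix that changes in $O(1)$ entries per step. We find the lists $S_j$ from sketches stored in the same inverse.

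\begin{lemma}\label{lem:impl}
With probability at least $0.99$, a run of \ALG\ can be reproduced exactly in $\Ot(n^{1+\zeta}\log(1/\eta))$ operations. The implementation maintains $\bar x$, $F$ and $\lambda$ explicitly, and it outputs the iterate when the run ends or is interrupted.
\end{lemma}

\begin{proof}
For $j<L$ let $k_j=16\cdot2^j/\epsilon^2$. If $k_j\le n$, let $\Phi_j$ be the matrix of Fact~\ref{fact:sketch} with $k=k_j$ and $\delta=1/(200T)$. Otherwise let $\Phi_j$ be the identity. Thus $\Phi_j$ has $\Ot(\min\{2^j,n\})$ rows. Let $\Phi$ be the matrix obtained by stacking the $\Phi_j$.

\emph{The linear system.} We maintain a set $F_0\subseteq F$ such that the rows of $A$ and the vectors $e_i$, $i\in F_0$, are linearly independent and span every $e_i$ with $i\in F$. The equations $Ax=b$ and $x_{F_0}=\bar x_{F_0}$ then define $\cA$. Let $\chi_i=0$ for $i\in F_0$ and $\chi_i=1$ otherwise. Consider the following square system in the unknowns $x,v,z,y,w,f,\theta_1,\theta_2$:
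\begin{gather*}
Ax=\theta_1b,\qquad z=\theta_1\one+\theta_2c-A^\top y,\qquad w=\Phi v,\qquad f=c^\top x,\qquad\theta_1=1,\qquad\theta_2=\lambda,\\
x_i=\bar x_i\theta_1+\bar x_iv_i,\qquad\chi_i\bar x_iz_i+v_i=\chi_i\theta_1\qquad(i=1,\dots,n).
\end{gather*}
These are the optimality conditions for the iterate, so the solution contains $x$, $v$, $\Phi v$ and $c^\top x$. (On $F_0$ the unknown $z_i$ is a multiplier that we do not use.) The matrix $M$ of the system has order $\Ot(n)$ and does not depend on $\lambda$. The right-hand side has at most two nonzero entries. Hence any one unknown can be computed from two entries of $M^{-1}$. The two entries for $f$ are $c^\top x(0)$ and $-E$.

To see that $M$ is nonsingular, take a solution of the homogeneous system. It has $x\in\ker A$ and $z\in\im A^\top$, so $x^\top z=0$. Also $v_{F_0}=0$, and for $i\notin F_0$ the product $x_iz_i$ is a negative multiple of $v_i^2$. Therefore $x=v=0$, and $z=-A^\top y$ is supported on $F_0$. So $M$ is nonsingular exactly when the rows of $A$ and the $e_i$, $i\in F_0$, are independent. This argument remains valid if the occurrences of $\bar x_i$ are replaced by different positive numbers. It does not involve the coefficients of $\theta_1$ outside the equation $\theta_1=1$.

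\emph{Steps.} We keep $M$ in the data structure of Definition~\ref{def:zeta}. An advance only reads $E$. A refresh reads $x_i$ and the current cost $f$, and then changes the three occurrences of $\bar x_i$ one at a time. If $i$ is not to be frozen, it sets $\lambda=\max\{0,(c^\top x(0)-f)/E\}$ using the new values of $c^\top x(0)$ and $E$.

If $i$ is to be frozen, we test whether setting the coefficient $\chi_i\bar x_i$ to zero makes $M$ singular. One query suffices, since adding $a$ to the entry $M_{k\ell}$ multiplies the determinant by $1+a(M^{-1})_{\ell k}$. If $M$ stays nonsingular, we add $i$ to $F_0$ and set $\chi_i=0$. Otherwise $e_i$ is already spanned, and $F_0$ does not change.

\emph{Lists.} For each $j$ we keep an extra copy of the data structure, which is in its state at the last multiple of $2^j$. We also keep the value of $\lambda$ at that time. Suppose that $2^j$ divides $t$, and let $u=v^t-v^{t-2^j}$. We compute $\Phi_ju$ with $\Ot(2^j)$ queries to the current copy and the old copy.

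Lemmas~\ref{lem:drift} and~\ref{lem:valid} give $\norm u_2^2\le2^j$. By Fact~\ref{fact:sketch} we therefore obtain $\hat u$ with $\norm{\hat u-u}_\infty\le\epsilon/4$. Every coordinate with $|u_i|\ge\epsilon$ has $|\hat u_i|\ge3\epsilon/4$. Every coordinate with $|\hat u_i|\ge3\epsilon/4$ has $|u_i|\ge\epsilon/2$, so there are at most $4\cdot2^j/\epsilon^2$ of these. We compute $u_i$ exactly for each of them, which determines $S_j$. Finally, we apply the last $O(2^j)$ updates to the old copy.

\emph{Cost and success probability.} Computing $S_j$ takes $\Ot(2^j)$ data structure operations and $\Ot(n)$ other operations, and this happens once every $2^j$ steps. Reading the last iterate takes $O(n)$ queries. The total is $\Ot(n^{1+\zeta}+Tn^\zeta)$.

Algorithm~\ref{alg:lazy} is deterministic, so the at most $2T$ vectors $u$ that arise in it do not depend on $\Phi$. With probability at least $0.99$, Fact~\ref{fact:sketch} succeeds for all of them. In that case the implementation agrees with Algorithm~\ref{alg:lazy}, by induction on $t$.
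\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $k=0,1,2,\dots$, run Algorithm~\ref{alg:exact} with the guess $(2n)^{2^k}$ for $\Lambda$, using Lemma~\ref{lem:impl} with fresh randomness. Abandon an attempt if it exceeds its operation bound or reaches an undefined operation. Otherwise, check in $O(n^2)$ operations whether its output is feasible and strictly complementary, and stop if it is. Thus the output is always correct.

Attempt $k$ costs $2^k(k+\log 2n)^{O(1)}n^{1+\zeta}$ operations. Once the guess is at least $\Lambda$, each attempt succeeds with probability at least $0.97$. The expected total cost is therefore $\Ot(n^{1+\zeta}\log(n+\Lambda))$.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{0/1 Polytopes and Markov Decision Processes}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
A polytope with 0/1 vertices has vertex ratio $1$. If no variable is identically zero, the average of its vertices is positive.

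A Markov decision process with $k\le n$ states is solved by the linear program with variables $x(u,a)\ge0$ and one constraint
\[
\sum_ax(u',a)-\gamma\sum_{u,a}\Pr(u'\mid u,a)\,x(u,a)=1
\]
for each state $u'$ (see \cite{Ye05}). Summing the constraints gives $\one^\top x=k/(1-\gamma)$. Every feasible $x$ has $\sum_ax(u',a)\ge1$ for each $u'$. A vertex has at most $k$ nonzero entries, so it has exactly one for each state, and this entry lies in $[1,k/(1-\gamma)]$. Hence $\Lambda\le n/(1-\gamma)$. The policy that chooses actions uniformly gives a positive feasible point. So Theorem~\ref{thm:main} applies. Choosing in each state an action in the support of the optimal solution gives an optimal policy.
\end{proof}

\subsection{Programs with Bounded Circuit Imbalance}

For a subspace $W\subseteq\R^n$, define the polytope
\[
P_W=\{(p,p')\in\R^{2n}_{\ge0}:\ p-p'\in W,\ \one^\top p+\one^\top p'=1\}.
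\]

\begin{lemma}\label{lem:double}
The polytope $P_W$ contains a positive point, and the nonzero entries of its vertices lie in $[1/(2n\kappa(W)),1]$. In particular, its vertex ratio is at most $2n\kappa(W)$.
\end{lemma}

\begin{proof}
The point $p=p'=\one/(2n)$ is feasible. Let $(p,p')$ be a vertex. It is the only point of $P_W$ whose support is contained in its own support. If $p_i,p_i'>0$ for some $i$, it therefore equals $(e_i,e_i)/2$. Otherwise $p-p'\ne0$, and Fact~\ref{fact:kappa} gives an elementary vector $g$ whose signs agree with those of $p-p'$. The vertex then equals $(g^+,g^-)/\norm g_1$, where $g^+$ and $g^-$ are the positive and negative parts of $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:feas}]
Find $d$ with $Ad=b$. (If there is none, linear algebra gives $y$ with $A^\top y=0$ and $b^\top y<0$.) Let the rows of $B$ be a basis of $\ker A$, and let $W=\ker B=\im A^\top$. Then $\kappa(W)=\kappa(A)$. For a guess $\hat\kappa$, put $C=2n\hat\kappa\norm d_\infty+1$. Use Theorem~\ref{thm:main} to minimize $d^\top(p-p')+C\,\one^\top p'$ over $P_W$.

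The dual program maximizes $\theta$ subject to $B^\top u+\theta\one\le d$ and $-B^\top u+\theta\one\le C\one-d$. If the optimal value is nonnegative, then $x=d-B^\top u$ satisfies $x\ge\theta\one\ge0$ and $Ax=b$.

Suppose that the optimal value is negative and that $\hat\kappa\ge\kappa(A)$. By Lemma~\ref{lem:double}, every vertex with $p'\ne0$ costs at least $C/(2n\hat\kappa)-\norm d_\infty>0$. Thus the optimal solution has $p'=0$. Writing $p=A^\top y$, we get $A^\top y\ge0$ and $b^\top y=d^\top p<0$.

We start with $\hat\kappa=2$ and square it until one of the two outputs is found. This takes $O(\log\log(4\kappa(A)))$ calls to Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
We first prove the bound with $\kappa_b$. Let $B$ and $d$ be as above. The feasible slacks of $(D)$ are the solutions of $Bs=Bc$, $s\ge0$. Since $\kappa(B)=\kappa(A)\le\kappa_b$, Theorem~\ref{thm:feas} decides the feasibility of both programs within the stated time. Suppose that both are feasible.

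Let $\hat A=[A\ \ {-b}]$ and $W=\ker\hat A$. Use Theorem~\ref{thm:main} to minimize $\one^\top p'$ over $P_W$. The optimal value is $0$ because $P\ne\emptyset$. By strict complementarity, we obtain $p\in K$ and $w=-\hat A^\top u\ge0$ with complementary supports. Since $w$ is orthogonal to $K$, every vector of $K$ is supported in $\supp(p)$. In particular $p_{n+1}>0$, so $b^\top u=w_{n+1}=0$.

Let $S=\supp(p)\setminus\{n+1\}$. The variables outside $S$ vanish on $P$, and the program restricted to $S$ has the positive point $p_S/p_{n+1}$. Its vertex ratio is at most $\kappa_b$, because the extreme rays of $K$ are elementary vectors of $W$. Theorem~\ref{thm:main} gives optimal solutions $x$ and $y$ of the restricted program. (If $S$ is empty, take $x=0$ and $y=0$.) Adding $Cu$ to $y$ keeps the dual objective fixed and adds $Cw_i$ to the $i$th slack. A large enough $C$ therefore makes $y$ feasible, and hence optimal, for $(D)$.

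For the bound with $\kappa_c$, apply the above to $\min\{d^\top s:Bs=Bc,\ s\ge0\}$. This program is equivalent to $(D)$, and its optimal dual slacks are the optimal solutions of $(P)$. The kernel of $[B\ \ {-Bc}]$ is the row space of $\big[\begin{smallmatrix}A&0\\ c^\top&1\end{smallmatrix}\big]$, so its circuit imbalance is $\kappa_c$ by Fact~\ref{fact:kappa}. Interleaving the two algorithms gives the minimum of the two bounds.
\end{proof}

\appendix

\section{Omitted Proofs from Section~\ref{sec:alg}}\label{app:alg}

Let $q'$ be the derivative of $q$ in its first argument. If $|v_i|\le h$, then
\begin{equation}\label{eq:taylor}
|q(x_i;\bar x_i)-\phi(x_i)|=\Big|\ln(1+v_i)-v_i+\frac{v_i^2}2\Big|\le\frac{h^3}2,\qquad q'(x_i;\bar x_i)=1-\frac{1-v_i^2}{x_i}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
We write $x,v,\lambda,Q$ for the values before the step and $x^+,v^+,\lambda^+,Q^+$ for the values after it.

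In an advance, the cost falls by $(\lambda^+-\lambda)E$, and $V$ rises by $\sigma$ according to \eqref{eq:E}. Moreover,
\[
\norm{v^+-v}_2^2=(\lambda^+-\lambda)^2E\le\big((\lambda^+)^2-\lambda^2\big)E=2\sigma\le\epsilon^2 .
\]

Now consider a refresh of $i$. If $i$ was already frozen, nothing changes and $v_i=0$. Otherwise $\bar x_i^+=x_i$, so \eqref{eq:taylor} gives
\begin{equation}\label{eq:refresh}
|Q^+(x)-Q(x)|\le h^3/2,\qquad\nabla Q^+(x)=\nabla Q(x)-(v_i^2/x_i)\,e_i .
\end{equation}
If $i$ becomes frozen, the new affine space lies in the old one and contains $x$, and $Q^+-Q$ is constant on it. Hence $x^+=x$ and $v_i^+=0$, and the claims follow.

If $i$ does not become frozen, let $d=x^+-x$ and $u_k=d_k/\bar x_k^+$. By the choice of $\lambda^+$ we have $c^\top d\le0$ and $\lambda^+c^\top d=0$. Applying \eqref{eq:opt} before and after the step gives $\nabla Q(x)^\top d\ge0$ and $\nabla Q^+(x^+)^\top d=0$. By \eqref{eq:refresh},
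\[
\norm u_2^2=\big(\nabla Q^+(x^+)-\nabla Q^+(x)\big)^\top d\le v_i^2u_i .
\]
Thus $\norm u_2\le h^2\le\epsilon$. This proves the claims on $v^+$, since $v_i^+=u_i$ and $v_k^+-v_k=u_k$ for $k\ne i$. Finally, $\nabla Q^+(x^+)^\top d=0$ implies $Q^+(x)=Q^+(x^+)+\norm u_2^2/2$. Therefore $|Q^+(x^+)-Q(x)|\le h^3/2+h^4/2\le\sigma/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
Let $d=x^t-x^r$. Then $Ad=0$ and $d$ vanishes on $F^r$, and $c^\top d\le0$ by Lemma~\ref{lem:step}. So \eqref{eq:opt} gives $\nabla Q^r(x^r)^\top d\ge0$. Define
\[
D_i=q(x_i^t;\bar x_i^t)-q(x_i^r;\bar x_i^r)-q'(x_i^r;\bar x_i^r)\,d_i .
\]
By Lemma~\ref{lem:step}, $\sum_iD_i\le V^t-V^r\le\sigma(t-r)$.

For $i\in U$ the two quadratics are the same, so $D_i=(v_i^t-v_i^r)^2/2$. For $i\notin U$, put $\rho=x_i^t/x_i^r>0$ and $a=(v_i^r)^2\le h^2$. By \eqref{eq:taylor},
\[
D_i\ge-\ln\rho+(1-a)(\rho-1)-h^3\ge\ln(1-a)+a-h^3\ge-a^2-h^3\ge-\sigma,
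\]
where the second inequality minimizes over $\rho$. At most $t-r$ coordinates lie outside $U$. Hence $\frac12\sum_{i\in U}(v_i^t-v_i^r)^2\le2\sigma(t-r)$.

Each coordinate outside $U$ contributes at most $4h^2$ to $\norm{v^t-v^r}_2^2$. The second claim follows because $4\sigma+4h^2\le1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:valid}]
We use induction on $t$. Time $0$ is valid. Suppose that all times before $t$ are valid. By Lemma~\ref{lem:drift}, every list $S_j$ created before time $t$ has at most $\lfloor2^j/(2L)\rfloor$ elements. Any $2^j$ consecutive steps include at least that many steps congruent to $j$ modulo $2L$. So all elements of such a list have been refreshed once $2^j$ further steps have been made.

Frozen coordinates have $v_i^t=0$, so fix $i\notin F^t$. Let $r\le t$ be the last step in which $i$ was refreshed, with $r=0$ if there is none. Then $|v_i^r|\le\epsilon$ by Lemma~\ref{lem:step}, and we may assume that $r<t$.

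Call an interval $(a,a+2^j]$ \emph{settled} if $2^j$ divides $a$, $a\ge r$ and $a+2^{j+1}\le t$. Such an interval ends before time $t$, and $j<L$ because $t<2^L$. Over a settled interval, $v_i$ changes by less than $\epsilon$. Indeed, otherwise $i$ would enter $S_j$ at time $a+2^j$ and would be refreshed by time $a+2^{j+1}\le t$, contrary to the choice of $r$.

Every unit interval in $(r,t-1]$ is settled. Hence the maximal settled intervals partition $(r,t-1]$. If $(a,a+2^j]$ is maximal, its dyadic parent is not settled. This forces $a\in[r,r+2^j)$ or $a\in(t-2^{j+2},t-2^{j+1}]$, which leaves at most three values of $a$ for each $j$. Step $t$ changes $v_i$ by at most $\epsilon$, again by Lemma~\ref{lem:step}. Altogether $|v_i^t|\le(3L+2)\epsilon\le h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
Equation \eqref{eq:opt} holds by the definition of the iterate. Lemma~\ref{lem:valid} gives $|v_i|\le h$, and $x_iz_i=1-v_i^2$. An unfrozen coordinate has $\bar x_i>\eta$, so $x_i\ge\eta/2$. A frozen coordinate keeps the value it had just before it was frozen, which lies in $[\eta/2,\eta]$. This proves (a).

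At most $t/2+L$ of the first $t$ steps are refreshes. By Lemma~\ref{lem:step},
\[
V^t\ge\sigma\Big(\frac t2-L\Big)-\frac\sigma2\Big(\frac t2+L\Big)=\frac\sigma4(t-6L).
\]
On the other hand, \eqref{eq:taylor} and (a) give $V^t\le\one^\top x+n\ln(2/\eta)$. If $\one^\top x\le14n$, then $t\le4n(14+\ln(2/\eta))/\sigma+6L<T$.
\end{proof}

\section{Omitted Proofs from Section~\ref{sec:exact}}

We repeatedly use two consequences of Theorem~\ref{thm:path}(a): $z_i\ge1/(2x_i)>0$, and $z^\top x$ is at most the number of variables.

\begin{proof}[Proof of Lemma~\ref{lem:center}]
Let $\mathcal B'=\mathcal B/R$ and $\delta=1/R^2$, so that $\mathcal B'$ meets $[\delta,1]^n$. Let $\one-a$ be the orthogonal projection of $\one$ onto $\mathcal B'$. Then $\norm a_2\le\sqrt n$. Run \ALG\ on the affine space $\{(x,\theta):x-\theta a\in\mathcal B'\}$, which contains $(\one,1)$, with cost function $\theta$. Interrupt the run when a variable is first frozen.

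Suppose that $F=\emptyset$, and let $p\in\mathcal B'\cap[0,1]^n$. Equation \eqref{eq:opt} with $d=(p,0)-(x,\theta)$ gives
\[
z^\top(p,0)+\one^\top(x,\theta)=z^\top(x,\theta)+\one^\top p-\lambda\theta\le(n+1)+n\le3n .
\]
Hence $\one^\top(x,\theta)\le3n$ and $\sum_ip_i/x_i\le6n$. Taking $p\in[\delta,1]^n$ shows that $x_i\ge\delta/(6n)>\eta$ for all $i$.

While $F=\emptyset$ the cost is not constant, so $E>0$, and $t<T$ by Theorem~\ref{thm:path}(b). Some variable is therefore eventually frozen, and it must be $\theta$. That step does not move the iterate, so the bounds above still hold. Now $|\theta a_i|\le\eta\sqrt n\le x_i/2$. Thus $x-\theta a\in\mathcal B'$ lies between $x/2$ and $3x/2$, and $x^\circ=R(x-\theta a)$ has the stated properties.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:near}]
Write $(x,1)$ as a sum of vectors on extreme rays of $K$. If a summand $(p,\tau)$ has $p_F\ne0$, then all of its entries are at most $\Gamma\norm{p_F}_1$. The sum of these summands therefore has all entries at most
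\[
\Gamma\norm{x_F}_1\le\beta:=\Gamma n\eta=\frac\xi{240n^2}.
\]
Let $(x',\tau')$ be the sum of the other summands. Then $x'_F=0$, $0\le x-x'\le\beta\one$ and $1-\beta\le\tau'\le1$.

We have $x'=\tau'p+d$, where $p$ is a convex combination of vertices and $d$ is a recession direction with $0\le d\le x$ and $d_F=0$. Since the optimum is finite, $c^\top d\ge0$. So \eqref{eq:opt} gives $\one^\top d\le z^\top d\le z^\top x\le n$. By \eqref{eq:normal}, $\one^\top x\le12n+n+n\beta\le14n$.

Put $\hat x=x'/\tau'\in P$. Then $\hat x\le2x$ and $|\hat x_i-x_i|\le2\beta x_i+\beta\le29n\beta$. Hence $\norm{\hat x-x}_2\le29n^{3/2}\beta\le\xi/8$.
\end{proof}

A refresh multiplies $\bar x_i$ by at least $1-h$. At time $t_i$ we therefore have $(1-h)\xi\le\bar x_i\le\xi$, and so
\begin{equation}\label{eq:marked}
\xi/2\le x_i^{t_i}\le2\xi .
\end{equation}
Since $\eta<(1-h)\xi$, a coordinate is marked strictly before it is frozen. A coordinate outside $N$ has $x_i\ge\xi/2$ at all times. For the remaining proofs, fix an optimal vertex $x^*$.

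\begin{proof}[Proof of Lemma~\ref{lem:gap}]
All values are taken at time $t$. By the choice of $t$, $p_F=0$. Assume for now that $x_F^*=0$ as well. Equation \eqref{eq:opt} with $d=\hat x-x^*$ gives
\[
z^\top x^*=z^\top\hat x-\one^\top\hat x+\one^\top x^*-\lambda\gap(\hat x,1)\le2n+12n=14n .
\]
With $d=p-\tau x^*$ it gives
\[
\lambda\gap(p,\tau)=z^\top p-\tau z^\top x^*-\one^\top p+\tau\one^\top x^*\ge z^\top p-15n .
\]
Let $i\in\supp(p)$ be the coordinate marked at time $t$. Then $p_i\ge1/\Gamma$, and $z_i\ge1/(4\xi)$ by \eqref{eq:marked}. Hence $z^\top p\ge16n$, and $\lambda\gap(p,\tau)\ge n\ge1$.

It remains to remove the assumption. Suppose that $\supp(x^*)$ meets $N$. At the first time that one of its coordinates is marked, $x_F^*=0$. So the argument above applies to the ray through $(x^*,1)$. This is impossible, because that ray has gap $0$. Thus $x_N^*=0$, and $x_F^*=0$ at all times.
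\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:primal}]
At the end of the run $E=0$, so $c^\top d=0$ for every $d\in\ker A$ with $d_F=0$. Since $x_F^*=0$, every point of $P$ that vanishes on $F$ is optimal. In particular, the point $\hat x$ of Lemma~\ref{lem:near} is optimal. Then $(\hat x,1)$ is a sum of extreme rays of gap $0$, and Lemma~\ref{lem:gap} gives $\hat x_N=0$.

So $\hat x$ lies in the affine space onto which we project, and $\norm{\tilde x-x}_2\le\norm{\hat x-x}_2\le\xi/8$. For $i\notin N$ this gives $\tilde x_i\ge\xi/2-\xi/8>0$. Thus $\tilde x\in P$. It vanishes on $F\subseteq N$, so it is optimal.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
Fix $i\in N$.

\emph{Some optimal slack has $\mu_is_i\ge1$.} Let $(p,\tau)$ be an extreme ray of $K$ with largest entry $1$ and $p_i>0$. Such a ray exists because $\one\in P$. The time $t$ in Lemma~\ref{lem:gap} is at most $t_i$, so $\mu_i\gap(p,\tau)\ge1\ge p_i$. In particular, $\mu_i>0$. The inequality $\gap(p,\tau)\ge p_i/\mu_i$ is trivial when $p_i=0$, so it holds on all of $K$. Hence $(c-e_i/\mu_i)^\top x\ge\OPT$ for all $x\in P$. By duality there is $y$ with $A^\top y\le c-e_i/\mu_i$ and $b^\top y\ge\OPT$. This $y$ is optimal for $(D)$, and its slack has $s_i\ge1/\mu_i$.

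\emph{Every optimal slack has $\mu_is_i\le R'$.} Let $\hat x$ be the point of Lemma~\ref{lem:near} at time $t_i$. Then $\one^\top\hat x\le28n$, and $\hat x_i\ge\xi/4$ by \eqref{eq:marked}. Choose $r\le t_i$ with $\lambda^r=\mu_i$. Both $\hat x$ and $x^*$ vanish on $F^r$, and the entries of $z^r$ are at most $2/\eta$. Equation \eqref{eq:opt} at time $r$, with $d=\hat x-x^*$, gives
\[
\mu_i\gap(\hat x,1)\le(z^r)^\top\hat x+\one^\top x^*\le\frac{56n}\eta+12n\le\frac{60n}\eta .
\]
An optimal slack satisfies $s_i\hat x_i\le s^\top\hat x=\gap(\hat x,1)$. Therefore $\mu_is_i\le240n/(\eta\xi)=R'$.

Now average the slacks from the first part over $i\in N$. The result is an optimal slack $s$ with $1/n\le\mu_is_i\le R'$ for all $i\in N$. It vanishes outside $N$ by complementary slackness with $\tilde x$.
\end{proof}

\section{An Admissible Exponent}

\begin{lemma}\label{lem:zeta}
The exponent $\zeta=1.37$ is admissible.
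\end{lemma}

\begin{proof}
The function $\omega(\cdot,\cdot,\cdot)$ is symmetric, monotone, homogeneous and subadditive. We have $\omega(1,0,0)=1$ and $\omega(1,1,0.321)=2$ \cite{VXXZ24}. We also have $\omega(1,1,1)\le9/4$ \cite{OAI26}; this bound is stated over $\mathbb C$, and hence holds over $\R$. Coordinatewise,
\begin{align*}
(1,0.555,0.814)&\le0.433\,(1,1,1)+0.381\,(1,0.321,1)+0.186\,(1,0,0),\\
(1,1,0.814)&\le0.727\,(1,1,1)+0.273\,(1,1,0.321).
\end{align*}
Thus $\omega(1,0.555,0.814)<1.923$ and $\omega(1,1,0.814)<2.182$. With $\alpha=0.555$ and $\beta=0.814$, the three exponents in Fact~\ref{fact:inverse} are at most $1.369$, $1.368$ and $1.368$.
\end{proof}

\section{Previous Works on Exact Linear Programming}\label{app:previous}

The following bounds are the closest to ours that we know of.
\begin{enumerate}
\item For running times that depend only on the constraint matrix:
\begin{itemize}
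\item Tardos \cite{Tar86} gave the first such algorithm, for integer matrices.
\item Layered least-squares methods solve general programs in $O(n^{3.5}\log(n+\kappa(A)))$ iterations \cite{VY96}. This was improved to $O(n^{2.5}\log n\log(n+\kappa^*))$ iterations, where $\kappa^*$ is the least circuit imbalance over column scalings \cite{DHNV20}.
\item Dadush, Natura, and V\'egh \cite{DNV20} use $O(m)$ approximate solves for feasibility, in about $mn^\omega\log(n+\kappa(A))$ operations. They use $O(mn)$ solves when both $b$ and $c$ are arbitrary, a case that we do not cover. Combined with solvers for tall programs, their method is faster than ours when $m$ is much smaller than $n$.
\end{itemize}
\item For well-scaled vertices:
\begin{itemize}
\item Frank and Tardos \cite{FT87} use lattice reduction to replace the costs by equivalent integers with polynomially many bits.
\item Chubanov \cite{Chu14a} solves programs that have a 0/1 optimal solution in $O(n^4\max\{m,\log n\})$ time, and \cite{Chu14b} extends this to optimal solutions with bounded ratios. His hypothesis concerns a single optimal solution and is weaker than ours.
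\item Kitahara and Mizuno \cite{KM13} bound the number of vertices visited by the simplex method by a polynomial in $n$ and the ratio between nonzero entries of vertices.
\item Ye \cite{Ye05} solves discounted Markov decision processes in $O(n^4\log\frac n{1-\gamma})$ operations.
\end{itemize}
\item The recent preprint \cite{SP26} solves all linear programs in $O(nm^2+m^{50})$ operations, with no condition number.
\end{enumerate}

\end{document}
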